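\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{A syzygy of the Faber--Zagier relations and the odd cohomology of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group of a genus $g$ surface with one boundary component has
non-zero rational cohomology in every odd degree from $g$ to $2g-1$, and that its Betti numbers
grow faster than any polynomial in $g$ already in degree $g+O(\sqrt g)$. The classes come from a
linear dependence among the Faber--Zagier relations. They are detected by a Hodge integral, which we
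compute by residues.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The theorems of Harer \cite{Ha} and of Madsen and Weiss \cite{MW} describe the low degree cohomology of
the mapping class group $\Gamma_g^1$ of a genus $g$ surface with one boundary component. With the stable
range of \cite{Bo} and \cite{RW}, they say that
\[
\Q[\kappa_1,\kappa_2,\dots]\rightarrow H^*(\Gamma_g^1,\Q)
\]
is an isomorphism in degrees at most $(2g-2)/3$. In particular there is no odd cohomology in these degrees.
Galatius, Kupers and Randal-Williams \cite{GKRW} found a secondary stability, which holds rationally in a range
of slope $4/5$ and rests on a vanishing line of slope $1$ for the $E_2$-homology. This raises the
question of how long the cohomology remains generated by the $\kappa$ classes, and of where the
first odd class occurs.

The Euler characteristic formula of Harer and Zagier \cite{HZ} shows that mapping class groups have
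a great deal of unstable cohomology, but it does not locate it. The infinite families obtained from
graph complexes by Chan, Galatius and Payne \cite{CGP} and by Payne and Willwacher \cite{PW} lie far
above the stable range, and the complete computations, such as \cite{Lo1} and \cite{To}, concern small
genus.

There is a simple source of odd classes. Let $\M_{g,1}$ be the moduli space of smooth pointed curves and
let $\psi$ be the cotangent class. The space of pointed curves with a non-zero tangent vector is a
classifying space for $\Gamma_g^1$, so that we have the Gysin sequence
\begin{equation}
H^{2i+1}(\Gamma_g^1,\Q)\rightarrow H^{2i}(\M_{g,1},\Q)\overset{\psi}{\rightarrow}H^{2i+2}(\M_{g,1},\Q).
\label{Gysin}
\end{equation}
Looijenga \cite{Lo2} proved that $\psi^g=0$ and Faber \cite{Fa} that $\psi^{g-1}\neq 0$, and this gives a class
of degree $2g-1$. For $g\leq 19$ the tautological ring of $\M_{g,1}$ is Gorenstein and its Betti numbers
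are known (see \cite{Yi} and \cite{Be}), and one gets further classes from (\ref{Gysin}) whenever these
numbers decrease. Such a count is not available in general. Indeed, Pixton \cite{Pi2} has
recently shown that the tautological ring of $\M_{25}$ is not Gorenstein. We know of no published
construction of odd classes, for unbounded $g$, in degree $cg$ with $c<2$.

Here we construct explicit elements of the kernel of $\psi$, starting from the middle degree of the
tautological ring. We will prove that, for every $g\geq 2$,
\[
H^k(\Gamma_g^1,\Q)\neq 0\quad\text{for every odd $k$ with } g\leq k\leq 2g-1
\]
(see Theorem \ref{T1}). Hence the range in which the cohomology of $\Gamma_g^1$ is tautological has slope at
most $1$. Furthermore, the odd cohomology becomes large immediately after degree $g$. Write $p(j)$ for the
number of partitions of $j$. If $k$ is the smallest odd integer such that $k\geq g+2j$, then
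\[
\dim H^k(\Gamma_g^1,\Q)\geq p(j)\quad\text{for every } g\geq 6(j+1)^2
\]
(see Theorem \ref{T2} and Corollary \ref{C2}). The same computation shows that $\kappa_e$ is non-zero on
$\Gamma_g^1$ as soon as $g\geq 2e+1$, whereas stability requires $g$ to be about $3e$ (see Corollary \ref{C1}).

Let us explain the construction. The Faber--Zagier relations, proved by Pandharipande and Pixton
\cite{PP} and extended to pointed curves in \cite{PPZ}, are built from two hypergeometric series $H_0$
and $H_1$. We only use those attached to the pencil $H_0-zH_1$: they say that the first Taylor coefficients at
$z=0$ of a certain $\kappa$ polynomial vanish. At $z=-1$ the pencil is tangent to the orbit of the group that rescales
the variable of the series. This tangency forces a linear dependence among the first $d+1$ Taylor
coefficients in codimension $d$, and all of these coefficients are relations on $\Gamma_g^1$ when $2d\geq g+1$. On
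$\M_{g,1}$ the corresponding combination of relations has no pure $\kappa$ term, so that it reads
\[
\psi\cdot\alpha_{g,d}=0.
\]
The main point is to show that $\alpha_{g,d}\neq 0$. We write its integral against
$\lambda_g\lambda_{g-1}$ and an arbitrary $\kappa$ polynomial as a residue of a rational differential form. The
division by $\psi$ creates two simple poles, and the residue theorem moves the computation to one of them,
where the answer has a definite sign.

Two limitations should be stated. First, we do not determine the first odd degree exactly:
together with stability, our result places it above $(2g-2)/3$ and at or below $g+1$. Second, the boundary component is essential to the
argument, and we make no claim about closed surfaces (see \S\ref{Final}).

In \S 2 we collect the two results that we need from the literature, namely the relations of \cite{PPZ}
and the $\lambda_g\lambda_{g-1}$ formula, and we put them in the form of generating series. In \S 3 we prove the
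syzygy and define $\alpha_{g,d}$. The residue computation occupies \S 4, and the consequences for mapping class
groups are drawn in \S 5.

We always assume that $g\geq 2$, and cohomology has rational coefficients. If $\beta$ is an inhomogeneous
class, $\beta_d$ is its component in $H^{2d}$. We write $[z^k]f$ for the coefficient of $z^k$ in a series $f$.

\section{Tautological classes on the universal curve}

Let $\pi_m:\Mb_{g,n+m}\rightarrow\Mb_{g,n}$ be the map forgetting the last $m$ points. On $\Mb_{g,1}$ we set
$\psi:=\psi_1$ and $\kappa_i:=\pi_{1*}(\psi_2^{i+1})$, so that $\kappa_0=2g-1$. If $\Psi\in R[[T]]$ is a series
with invertible constant term over a $\Q$-algebra $R$, we define
\[
K(\Psi):=\Psi(0)^{1-2g}\exp\Bigl(-\sum_{i\geq 1}\kappa_i\,[T^i]\log\frac{\Psi(T)}{\Psi(0)}\Bigr).
\]
We have $K(\Psi\Phi)=K(\Psi)K(\Phi)$. By \cite{AC}, for $a_i\geq 0$ the class
$\pi_{m*}(\prod_{i\geq 2}\psi_i^{a_i+1})$ is the sum, over the permutations of the $m$ forgotten points, of the
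products $\prod_C\kappa_{a(C)}$, where $C$ runs over the cycles and $a(C):=\sum_{i\in C}a_i$. In exponential form this reads
\begin{equation}
K(1-f)=\sum_{m\geq 0}\frac{1}{m!}\,\pi_{m*}\prod_{i=2}^{m+1}\psi_if(\psi_i).
\label{push}
\end{equation}
We will use it when $f(0)$ is a formal variable $z$, so that the sum converges $z$-adically.

\subsection{The relations}

Write $(a)_k:=a(a+1)\cdots(a+k-1)$ and set
\[
H_0(T):=\sum_{k\geq 0}\frac{(\frac16)_k(\frac56)_k}{k!}(2T)^k,\qquad
H_1(T):=\sum_{k\geq 0}\frac{(-\frac16)_k(\frac76)_k}{k!}(2T)^k.
\]
Then
\begin{equation}
[T^k]H_0=\frac{(6k)!}{216^k(2k)!(3k)!},\qquad [T^k]H_1=\frac{1+6k}{1-6k}\,[T^k]H_0.
\label{coeff}
\end{equation}
These are the two series of \cite{PPZ} with $T$ replaced by $-T/216$, a substitution which multiplies each
relation by a non-zero constant. Separating the trivial graph from the other ones in \cite[Theorem 1]{PPZ}
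gives the following statement.

\begin{theorem}
\label{PPZ}Let $a_1,\dots,a_n\in\{0,1\}$ and suppose that $3d>g-1+\sum a_i$ and $d+\sum a_i\equiv g-1 \bmod 2$.
Then the component in $H^{2d}(\Mb_{g,n})$ of
\[
\prod_{i=1}^nH_{a_i}(\psi_i)\cdot\sum_{m\geq 0}\frac1{m!}\,\pi_{m*}\prod_{i=n+1}^{n+m}\psi_i\bigl(1-H_0(\psi_i)\bigr)
\]
is a sum of classes pushed forward along the gluing maps of the boundary divisors.
\end{theorem}

We set
\[
\Psi_z:=H_0-zH_1,\qquad H_{\pm}:=\tfrac12(H_0\pm H_1),\qquad N:=3d-g-1.
\]

\begin{corollary}
\label{relations}Let $h\in\Q[[z]]$ and $\eta_z:=h(z)H_++h(-z)H_-$. Then
\[
[z^N]\bigl(\eta_z(\psi)K(\Psi_z)\bigr)_d=0\quad\text{in }H^{2d}(\M_{g,1}).
\]
\end{corollary}

\begin{proof}
Suppose that $a\in\{0,1\}$, $a+k\leq N$ and $a+k\equiv N\bmod 2$. We apply Theorem \ref{PPZ} to
$(a,1,\dots,1)$ on $\Mb_{g,k+1}$, multiply by $\psi_2\cdots\psi_{k+1}$, push forward to $\Mb_{g,1}$ and restrict to
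$\M_{g,1}$. A boundary divisor whose image meets $\M_{g,1}$ has a factor $\Mb_{0,S\cup\{*\}}$, where $S$ is a set
of markings. This factor has dimension $\#S-2$, so that the product of the $\psi_i$ with $i\in S-\{1\}$
vanishes on it. Hence the boundary does not contribute. For the same reason, once we have multiplied by the $\psi$ classes
of all the forgotten points, there is no difference between $\psi_i$ and its pull-back. Thus (\ref{push}), with
$f=1-H_0+zH_1$, gives
\[
[z^k]\bigl(H_a(\psi)K(\Psi_z)\bigr)_d=0.
\]
The coefficient of $H_0$ in $\eta_z$ is the even part of $h$ and the coefficient of $H_1$ is its odd part.
The claimed relation is therefore a linear combination of these ones.
\end{proof}

\subsection{The socle evaluation}

The next formula was conjectured by Faber \cite{Fa}, who also proved that the constant is non-zero. It was derived from
the Virasoro constraints in \cite{GP}; see \cite{LX} and \cite{BS} for direct proofs.

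\begin{theorem}
\label{socle}There is $c_g\in\Q^\times$ such that, whenever $k_i\geq 1$ and $\sum k_i=g-2+n$,
\[
\int_{\Mb_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\lambda_g\lambda_{g-1}=c_g\frac{(2g-3+n)!}{\prod_i(2k_i-1)!!}.
\]
\end{theorem}

With the convention $(-1)!!=1$, the formula remains true when exactly one exponent, say $k_1$, is zero. This follows by
induction on $n$ from the string equation, because then $\sum_{i\geq 2}(2k_i-1)=2g-3+n$. For $\beta\in H^*(\Mb_{g,1})$ we set
\[
\varepsilon(\beta):=\frac{1}{c_g(2g-2)!}\int_{\Mb_{g,1}}\beta\lambda_g\lambda_{g-1}.
\]
If $\beta$ restricts to zero on $\M_{g,1}$, then $\varepsilon(\beta)=0$. Indeed, by \cite[8.2.8]{De}, $\beta$ is then a sum of
classes pushed forward along the gluing maps, and $\lambda_g\lambda_{g-1}$ pulls back to zero along each of them
(see \cite{Fa}).

We attach to $\Psi=\sum_k\Psi_kT^k$ its Borel transform
\[
\widehat\Psi:=\sum_{k\geq 0}\frac{\Psi_k}{(2k+1)!!}X^{k+1/2},
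\]
and we denote by a prime the derivative with respect to $X$. Note that $2(\widehat{T\Psi})'=\widehat\Psi$.
We also write $\eta^\flat:=(\eta-\eta(0))/T$.

\begin{lemma}
\label{residue}If $\eta$ and $\Psi$ are series in $T$ and $\Psi(0)=1-z$, then
\[
\varepsilon\bigl(\eta^\flat(\psi)K(\Psi)\bigr)=-4\Res_{X=0}\widehat\eta\,'\,d\bigl(\widehat\Psi^{1-2g}\bigr)
+\eta(0)\,[X^g]\bigl(X^{-1/2}\widehat\Psi\bigr)^{1-2g}.
\]
\end{lemma}

\begin{proof}
Write $\xi:=\eta^\flat=\sum_j\xi_jT^j$. By (\ref{push}) and Theorem \ref{socle},
\[
\varepsilon\bigl(\xi(\psi)K(\Psi)\bigr)
=[X^{g-1}]\Bigl(\sum_j\frac{\xi_jX^j}{(2j-1)!!}\Bigr)\sum_{m\geq 0}\binom{2g-2+m}{m}\bigl(1-X^{-1/2}\widehat\Psi\bigr)^m
=2\Res_{X=0}\widehat\Psi^{1-2g}\,d\widehat\xi.
\]
Now substitute $\widehat\xi=2\widehat\eta\,'-\eta(0)X^{-1/2}$ and integrate the first term by parts.
\end{proof}

\section{The syzygy}

From now on we fix an integer $d$ such that
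\[
\frac{g+1}{2}\leq d\leq g
\]
and we set $e:=g-d$. Then $N\geq d$, $0\leq e<d$ and $N+e=2d-1$. We choose
\begin{equation}
h(z):=z^{N-d}(1-z)^{2g+d-1}\,\frac{5d+(5d-2)z}{(1+z)^2}\in\Q[[z]]
\label{h}
\end{equation}
and we let $\eta_z$ be as in Corollary \ref{relations}. Since $H_+(0)=1$ and $H_-(0)=0$, we have $\eta_z(0)=h(z)$.

A polynomial in the coefficients of a series with constant term $1$ is said to have \emph{weight} $d$ if it is homogeneous of degree $d$
when the coefficient of $T^k$ is given degree $k$.

\begin{lemma}
\label{syzygy}If $f$ has weight $d$, then
\[
[z^N]\,h(z)(1-z)^{1-2g}f\Bigl(\frac{\Psi_z}{1-z}\Bigr)=0.
\]
\end{lemma}

\begin{proof}
Set $v:=(1+z)/(1-z)$, so that $\Psi_z/(1-z)=H_++vH_-$. Then $F(v):=f(H_++vH_-)$ is a polynomial of degree at most $d$.
It follows from (\ref{coeff}) that
\[
H_-=-6\,T\frac{dH_+}{dT}.
\]
Hence $H_++vH_-\equiv H_+((1-6v)T)\bmod v^2$, and the homogeneity of $f$ gives $F(v)\equiv(1-6dv)F(0)\bmod v^2$.
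Consider the form
\[
F(v)\,\frac{1+(5d-1)v}{v^2(1-v)^{d+1}}\,dv.
\]
It is regular at infinity, and its residue at $v=0$ is $\bigl(-6d+(5d-1)+(d+1)\bigr)F(0)=0$. Therefore its residue at
$v=1$, that is at $z=0$, vanishes. In the coordinate $z$ the form is a non-zero constant times
\[
F(v)\,\frac{(1-z)^d\bigl(5d+(5d-2)z\bigr)}{z^{d+1}(1+z)^2}\,dz=F(v)\,h(z)(1-z)^{1-2g}\frac{dz}{z^{N+1}}.\qedhere
\]
\end{proof}

\begin{definition}
We set $\alpha=\alpha_{g,d}:=[z^N]\bigl(\eta_z^\flat(\psi)K(\Psi_z)\bigr)_{d-1}$. It is a polynomial in $\psi$ and the $\kappa$ classes,
which we view on $\Mb_{g,1}$ or on $\M_{g,1}$.
\end{definition}

\begin{proposition}
\label{killed}We have $\psi\alpha=0$ in $H^{2d}(\M_{g,1})$.
\end{proposition}

\begin{proof}
By definition,
\[
\psi\alpha=[z^N]\bigl(\eta_z(\psi)K(\Psi_z)\bigr)_d-[z^N]\,h(z)K(\Psi_z)_d.
\]
The first term vanishes by Corollary \ref{relations}. The coefficient of each $\kappa$ monomial in $K(\Psi_z)_d$ has the form
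$(1-z)^{1-2g}f(\Psi_z/(1-z))$ with $f$ of weight $d$, so that the second term vanishes by Lemma \ref{syzygy}.
\end{proof}

\section{The pairing with the $\kappa$ classes}

\subsection{Preliminary lemmas}

The Borel transforms of $H_0$ and $H_1$ are algebraic functions. We uniformize them by setting
\[
X^{1/2}=\sin 3\theta,\qquad c:=\cos 2\theta,\qquad s:=\sin 2\theta,
\]
so that
\[
X=X(c):=\tfrac12(1+3c-4c^3),\qquad \frac{dX}{dc}=\tfrac32(1-4c^2),\qquad s^2=1-c^2.
\]
In particular $c-1$ is a local coordinate at $X=0$. Since $(2k+1)!!=2^k(\frac32)_k$, the classical identity
\[
{}_2F_1\Bigl(\frac{1-a}2,\frac{1+a}2;\frac32;\sin^2\varphi\Bigr)=\frac{\sin a\varphi}{a\sin\varphi},
\]
with $a=\frac23$ and $a=\frac43$, gives $\widehat H_0=\frac32s$ and $\widehat H_1=\frac32sc$. Hence
$\widehat H_\pm=\frac34s(1\pm c)$ and, differentiating,
\begin{equation}
\widehat\eta_z{}'=\frac1{2s}\Bigl(h(z)\frac{1+c}{1+2c}-h(-z)\frac{1-c}{1-2c}\Bigr).
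\label{eta}
\end{equation}

We also need the functions $W_k:=\widehat{T^k\Psi_z}$. We have $W_0=\frac32s(1-zc)$ and $2W_k'=W_{k-1}$ for $k\geq 1$. Set
\[
\omega_k:=\Bigl(-\frac{27}8\Bigr)^k\frac{(2k)!}{(3k+1)!},\qquad\gamma_k:=\frac{3k+1}{3k+2}.
\]

\begin{lemma}
\label{W}For every $k\geq 0$ the following hold.
\begin{itemize}
\item[$(1)$] We have $W_k=s^{2k+1}(U_k(c)+zV_k(c))$, where $U_k$ (resp. $V_k$) is a polynomial of degree at most $k$ (resp. $k+1$)
with the parity of $k$ (resp. $k+1$).
\item[$(2)$] At the point $(c,s)=(-\frac12,\frac{\sqrt3}2)$ we have
\[
W_k=\frac{3s}2\,\omega_k(1+\gamma_kz),\qquad\frac{dW_0}{dc}=\frac3{4s}(1-z),\qquad\frac{dW_k}{dc}=0\ \text{ for }k\geq 1.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The solutions of $X(x)=X(c)$ other than $x=c$ are $x_\pm:=(-c\pm\sqrt3s)/2$. We claim that
\[
W_k=\frac{\sqrt3}{2^{k+1}k!}\int_{x_-}^{x_+}\bigl(X(c)-X(x)\bigr)^k(1+2zx)\,dx.
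\]
This is immediate for $k=0$. For $k\geq 1$ the right hand side vanishes at $\theta=0$ and satisfies the same recursion as $W_k$, because the integrand
vanishes at the end points. The claim follows. Substituting $x=-(c+\sqrt3us)/2$ in $X(c)-X(x)=2(x-c)(x-x_+)(x-x_-)$, we find
\[
W_k=\frac34\Bigl(\frac98\Bigr)^k\frac{s^{2k+1}}{k!}\int_{-1}^1(1-u^2)^k\Bigl(c+\frac{us}{\sqrt3}\Bigr)^k\bigl(1-z(c+\sqrt3us)\bigr)\,du.
\]
Odd powers of $u$ do not contribute, so that only even powers of $s$ occur in the integral. This gives $(1)$. At the point in $(2)$, the substitution $u=1-2t$ gives
\[
W_k=\frac{3s}2\Bigl(-\frac{27}8\Bigr)^k\frac1{k!}\int_0^1t^{2k}(1-t)^k\bigl(1+z(3t-1)\bigr)\,dt=\frac{3s}2\,\omega_k(1+\gamma_kz).
\]
The derivative of $W_0$ is computed directly. For $k\geq 1$ we have $dW_k/dc=\frac12W_{k-1}\,dX/dc$, and $dX/dc$ vanishes at $c=-\frac12$.
\end{proof}

For a series $f$ in $z$ we define
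\[
\langle f\rangle:=[z^N]\,h(z)(1-z)f(z)=[z^d]\,(1-z)^{2g+d}\,\frac{5d+(5d-2)z}{(1+z)^2}\,f(z).
\]

\begin{lemma}
\label{positive}If $0\leq m\leq d$ and $n\geq 1$ are integers and $0\leq\gamma\leq 1$, then
\[
\bigl\langle z^m(1+\gamma z)(1+z/2)^{-n}\bigr\rangle\neq 0.
\]
\end{lemma}

\begin{proof}
Replacing $z$ by $-z$ we see that, up to sign, this number is the coefficient of $z^{d-m}$ in
\[
(1+z)^{2g+d}\cdot\frac{5d-(5d-2)z}{1-z}\cdot\frac{1-\gamma z}{1-z}\cdot(1-z/2)^{-n}.
\]
Each of the four factors has non-negative coefficients and a positive constant term, and all the coefficients of the last one are positive.
\end{proof}

\subsection{The residue computation}

Let $\Phi=\sum_{k\geq 0}l_kT^k$, where $l_0=1$ and the other $l_k$ are variables of weight $k$. We write $\{\cdot\}_e$ for the part of weight $e$
of a series in these variables.

\begin{theorem}
\label{formula}Setting $C_g:=(\frac12-g)(\frac{16}{27})^g$, we have
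\[
\varepsilon\bigl(\alpha K(\Phi)\bigr)=C_g\Bigl\langle\Bigl\{\Bigl(\sum_{k\geq 0}l_k\omega_k(1+\gamma_kz)\Bigr)^{-2g}\Bigr\}_e\Bigr\rangle.
\]
\end{theorem}

\begin{proof}
The class $K(\Phi)_i$ has weight $i$, and $\varepsilon$ vanishes outside codimension $g-1=(d-1)+e$. Hence
\[
\varepsilon\bigl(\alpha K(\Phi)\bigr)=[z^N]\bigl\{\varepsilon\bigl(\eta_z^\flat(\psi)K(\Psi_z\Phi)\bigr)\bigr\}_e.
\]
We apply Lemma \ref{residue} to $\Psi=\Psi_z\Phi$, whose Borel transform is $W:=\sum_kl_kW_k$. The part of weight $e$ of the second
term in that lemma is $h(z)(1-z)^{1-2g}f(\Psi_z/(1-z))$, where $f$ has weight $g-e=d$ and coefficients in $\Q[l_1,l_2,\dots]$.
By Lemma \ref{syzygy} it does not contribute. We are left with
\[
\varepsilon\bigl(\alpha K(\Phi)\bigr)=-4\Res_{c=1}\Omega,\qquad\Omega:=[z^N]\,\widehat\eta_z{}'\,dG,\qquad G:=\{W^{1-2g}\}_e.
\]

The function $G$ is a linear combination of products $W_{k_1}\cdots W_{k_r}W_0^{1-2g-r}$ with $\sum k_i=e$. By Lemma \ref{W} $(1)$,
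\begin{equation}
[z^m]G=s^{1-2d}P_m(c),
\label{G}
\end{equation}
where $P_m$ is a polynomial of degree at most $e+m$ with the parity of $e+m$. It follows from (\ref{eta}) and (\ref{G}) that $\Omega$ is a
rational form in $c$, whose finite poles lie in $\{\pm1,\pm\frac12\}$. When $c\rightarrow\infty$, the coefficients of
$\widehat\eta_z{}'$ are $O(c^{-1})$. For $m\leq N$ the derivative of (\ref{G}) is $O(c^{e+N-2d})=O(c^{-1})$ as well. Hence $\Omega$ is regular at infinity.

The substitution $(c,s,z)\mapsto(-c,s,-z)$ multiplies $\widehat\eta_z{}'$ by $-1$ and $G$ by $(-1)^e$. Since $N+e$ is odd, $\Omega$ is invariant
under $c\mapsto-c$, and so it has equal residues at opposite points. The residue theorem now gives
\[
\Res_{c=1}\Omega=-\Res_{c=-1/2}\Omega.
\]
At $c=-\frac12$ we choose $s=\frac{\sqrt3}2$. There $G$ is regular, while $\widehat\eta_z{}'$ has a simple pole in $c$ with residue $h(z)/(8s)$. Therefore
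\[
\varepsilon\bigl(\alpha K(\Phi)\bigr)=[z^N]\,\frac{h(z)}{2s}\,(1-2g)\Bigl\{W^{-2g}\frac{dW}{dc}\Bigr\}_e\Big|_{c=-1/2}.
\]
Inserting the values of Lemma \ref{W} $(2)$ gives the formula.
\end{proof}

\begin{corollary}
\label{nonzero}We have $\varepsilon(\alpha\kappa_e)\neq 0$.
\end{corollary}

\begin{proof}
When $e\geq 1$, taking $\Phi=1+l_eT^e$ in Theorem \ref{formula} gives
\begin{equation}
\varepsilon(\alpha\kappa_e)=2gC_g\omega_e\bigl\langle(1+\gamma_ez)(1+z/2)^{-2g-1}\bigr\rangle.
\label{kappa}
\end{equation}
When $e=0$ we get $\varepsilon(\alpha)=C_g\langle(1+z/2)^{-2g}\rangle$, and $\kappa_0$ is a non-zero number. In both cases Lemma \ref{positive} applies.
\end{proof}

\section{The cohomology of mapping class groups}

\subsection{Non-vanishing}

\begin{theorem}
\label{T1}If $g\geq 2$, then $H^k(\Gamma_g^1,\Q)\neq 0$ for every odd $k$ such that $g\leq k\leq 2g-1$.
\end{theorem}

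\begin{proof}
Take $d=(k+1)/2$. The class $\alpha_{g,d}\in H^{k-1}(\M_{g,1})$ is killed by $\psi$, by Proposition \ref{killed}, and it is non-zero, by Corollary \ref{nonzero}.
The claim follows from (\ref{Gysin}).
\end{proof}

The pull-backs of the $\kappa_i$ to $\Gamma_g^1$ are, up to sign, the usual Miller--Morita--Mumford classes. For a partition $\mu$ with $\ell(\mu)$ parts we write
$\kappa_\mu:=\prod_i\kappa_{\mu_i}$.

\begin{corollary}
\label{C1}The monomials $\kappa_\mu$ such that $2|\mu|+\ell(\mu)\leq g$ are linearly independent in $H^*(\Gamma_g^1,\Q)$. In particular $\kappa_e\neq 0$ for $g\geq 2e+1$.
\end{corollary}

\begin{proof}
Let $e\geq 1$. If $\kappa_e$ vanished on $\Gamma_{2e+1}^1$, it would be a multiple of $\psi$ on $\M_{2e+1,1}$, and it would be killed by $\alpha_{2e+1,e+1}$. This contradicts Corollary \ref{nonzero}.
Hence there is $x_e\in H_{2e}(\Gamma_{2e+1}^1,\Q)$ on which $\kappa_e$ is non-zero. We conclude by the usual product argument (see \cite{Mi}). The boundary connected sum gives classes
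$x_\mu:=\prod_ix_{\mu_i}$ in genus $2|\mu|+\ell(\mu)$, and so in every larger genus. The $\kappa_i$ are primitive for this product. Therefore $\kappa_\nu(x_\mu)=0$ unless $\nu$ refines $\mu$, while $\kappa_\mu(x_\mu)\neq 0$.
\end{proof}

\subsection{Growth of the Betti numbers}

The kernel of $\psi$ is an ideal. Since Theorem \ref{formula} gives the pairing of $\alpha$ with every $\kappa$ polynomial, we can bound from below the part of this ideal generated by $\alpha$.

\begin{theorem}
\label{T2}Suppose that $j\geq 0$, $2d\geq g+1$ and $g-d\geq 3(j+1)^2$. Then
\[
\dim H^{2d+2j-1}(\Gamma_g^1,\Q)\geq p(j).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{T1} we may assume that $j\geq 1$. Let $\Phi_1:=\sum_{a=0}^ju_aT^a$, where $u_0=1$ and the other $u_a$ are variables of weight $a$. Write
$K(\Phi_1)_j=\sum_\mu u_\mu b_\mu$, where $\mu$ runs over the partitions of $j$ and $u_\mu:=\prod_iu_{\mu_i}$. By Proposition \ref{killed} and (\ref{Gysin}), it is enough to show that the classes
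$\alpha b_\mu$ are linearly independent on $\M_{g,1}$.

Suppose that $\sum_\mu\chi_\mu\alpha b_\mu=0$. Let $\chi$ be the linear form on series in the $u_a$ which sends $u_\mu$ to $\chi_\mu$ and kills the monomials of weight different from $j$.
We fix a partition $\mu=(\mu_1,\dots,\mu_m)$ of $j$ and we show that $\chi_\mu=0$.

\emph{Step 1: an identity at lattice points.} Let $\nu_0,\dots,\nu_m$ be positive integers with sum $e-j$, and let $\Phi_2:=1+\sum_{i=0}^mt_iT^{\nu_i}$, where the $t_i$ are new variables.
We use Theorem \ref{formula} with $\Phi=\Phi_1\Phi_2$, take the coefficient of $t_0\cdots t_m$ and apply $\chi$. The left hand side gives zero, because $K(\Phi)=K(\Phi_1)K(\Phi_2)$. Setting
\[
L_\nu:=\sum_{a=0}^ju_a\,\omega_{\nu+a}(1+\gamma_{\nu+a}z),
\]
the sum on the right hand side is $L_0+\sum_it_iL_{\nu_i}$. Hence
\begin{equation}
\chi\Bigl\langle L_0^{-2g-m-1}\prod_{i=0}^mL_{\nu_i}\Bigr\rangle=0.
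\label{lattice}
\end{equation}

\emph{Step 2: interpolation.} We have
\begin{equation}
\frac{\omega_{\nu+a}}{\omega_\nu}(1+\gamma_{\nu+a}z)=\Bigl(-\frac{27}8\Bigr)^a\frac{\prod_{i=1}^{2a}(2\nu+i)}{\prod_{i=2}^{3a+1}(3\nu+i)}\Bigl(1+\frac{3\nu+3a+1}{3\nu+3a+2}\,z\Bigr).
\label{ratio}
\end{equation}
It follows that, setting $D(\nu):=\prod_{i=2}^{3j+2}(3\nu+i)$, the expression $M(\nu):=D(\nu)L_\nu/\omega_\nu$ is a polynomial in $\nu$ of degree at most $3j+1$. Thus
\[
R(\nu_0,\dots,\nu_m):=\chi\Bigl\langle L_0^{-2g-m-1}\prod_{i=0}^mM(\nu_i)\Bigr\rangle
\]
is a polynomial of total degree at most $(m+1)(3j+1)$. By (\ref{lattice}) it vanishes at the positive integral points of the hyperplane $\sum\nu_i=e-j$. These are the lattice points of a standard simplex dilated by the factor
$e-j-m-1$, and a polynomial on the hyperplane whose degree is at most this factor is determined by its values there. Since $m\leq j$ and $e\geq 3(j+1)^2$, we have
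\[
e-j-m-1\geq(m+1)(3j+1).
\]
Therefore $R$ vanishes on the whole hyperplane.

\emph{Step 3: specialization.} We evaluate $R$ at the point of the hyperplane given by
\[
\nu_i=-\mu_i-\tfrac23\quad(1\leq i\leq m),\qquad\nu_0=e+\tfrac23m.
\]
For $i\geq 1$ the number $\nu_i$ is a simple zero of $D$. By (\ref{ratio}), the coefficient of $u_a$ in $M(\nu_i)$ is then zero for $a<\mu_i$, and it is a non-zero multiple of $z$ for $a=\mu_i$.
Hence $\prod_{i\geq 1}M(\nu_i)$ is a non-zero multiple of $z^mu_\mu$ plus terms of weight larger than $j$. In the remaining factors only the terms of weight zero matter, and $D(\nu_0)\neq 0$. We find
\[
\chi_\mu\cdot\bigl\langle z^m(1+\gamma_{\nu_0}z)(1+z/2)^{-2g-m-1}\bigr\rangle=0,
\]
where $\gamma_{\nu_0}=(3\nu_0+1)/(3\nu_0+2)$ lies between $0$ and $1$. Since $m\leq e<d$, Lemma \ref{positive} gives $\chi_\mu=0$.
\end{proof}

\begin{corollary}
\label{C2}The odd Betti numbers of $\Gamma_g^1$ satisfy the following bounds.
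\begin{itemize}
\item[$(1)$] If $g\geq 6(j+1)^2$ and $k$ is the smallest odd integer such that $k\geq g+2j$, then $\dim H^k(\Gamma_g^1,\Q)\geq p(j)$.
\item[$(2)$] For every $0<\delta<1$ there is $C>0$ such that, for $g$ large enough,
\[
\dim H^k(\Gamma_g^1,\Q)\geq\exp\bigl(Cg^{1/4}\bigr)\quad\text{for every odd $k$ with }g+\sqrt g\leq k\leq(2-\delta)g.
\]
\end{itemize}
\end{corollary}

\begin{proof}
For $(1)$ take $d=\lceil(g+1)/2\rceil$. The proof of Theorem \ref{T2} only uses the inequality $e\geq j+(j+1)(3j+2)=3(j+1)^2-1$, and this holds because $e\geq g/2-1$.
For $(2)$ take $j=\lfloor\sqrt{\delta g}/3\rfloor$ and $d=(k+1)/2-j$ in Theorem \ref{T2}, and recall that $\log p(j)\sim\pi\sqrt{2j/3}$.
\end{proof}

\subsection{\label{Final}Final remarks}

The smallest case with $k=g$ can be followed by hand, and it tests all the constants. Let $g=3$ and $d=2$. Then $N=2$ and $h(z)=10-82z+308z^2+\cdots$, and the definition gives
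\[
\alpha_{3,2}=560\,\psi-112\,\kappa_1.
\]
By Theorem \ref{socle} we have $\varepsilon(\psi^2)=\frac13$, $\varepsilon(\psi\kappa_1)=\frac53$ and $\varepsilon(\kappa_1^2)=3$. Hence $\varepsilon(\alpha_{3,2}\psi)=0$, in agreement with Proposition \ref{killed}, and
$\varepsilon(\alpha_{3,2}\kappa_1)=\frac{1792}3$. On the other hand $\omega_1=-\frac9{32}$ and the bracket in (\ref{kappa}) equals $\frac{3402}5$, so that (\ref{kappa}) also gives $\frac{1792}3$.

The group $\Gamma_g^1$ is a retract of the mapping class group of any genus $g$ surface with non-empty boundary and any number of punctures. Indeed, one can glue a planar surface to the boundary, and then fill in
the punctures and all the boundary components but one. Hence Theorems \ref{T1} and \ref{T2} hold for all these groups.

The situation is different for closed surfaces. On $\M_g$ the Faber--Zagier relations give the vanishing of the Taylor coefficients of only one parity, whereas the series (\ref{h}) has both an even and an odd part.
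The marked point supplies the missing parity through the insertion $H_1(\psi)$, and the two insertions $H_0(\psi)$ and $H_1(\psi)$ become equal once $\psi$ is set to zero.

\begin{thebibliography}{GKRW}

\bibitem[AC]{AC} E. Arbarello and M. Cornalba, \emph{Combinatorial and algebro-geometric cohomology classes on the moduli spaces of curves}, J. Algebraic Geom. 5 (1996).

\bibitem[Be]{Be} O. Bergvall, \emph{Relations in the tautological ring of the universal curve}, arXiv:2007.15972.

\bibitem[Bo]{Bo} S. Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012).

\bibitem[BS]{BS} A. Buryak and S. Shadrin, \emph{A new proof of Faber's intersection number conjecture}, Adv. Math. 228 (2011).

\bibitem[CGP]{CGP} M. Chan, S. Galatius and S. Payne, \emph{Tropical curves, graph complexes, and top weight cohomology of $\M_g$}, J. Amer. Math. Soc. 34 (2021).

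\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[Fa]{Fa} C. Faber, \emph{A conjectural description of the tautological ring of the moduli space of curves}, in: Moduli of curves and abelian varieties, Vieweg, 1999; arXiv:math/9711218.

\bibitem[GKRW]{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES 130 (2019).

\bibitem[GP]{GP} E. Getzler and R. Pandharipande, \emph{Virasoro constraints and the Chern classes of the Hodge bundle}, Nuclear Phys. B 530 (1998).

\bibitem[Ha]{Ha} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem[HZ]{HZ} J. Harer and D. Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986).

\bibitem[LX]{LX} K. Liu and H. Xu, \emph{A proof of the Faber intersection number conjecture}, J. Differential Geom. 83 (2009).

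\bibitem[Lo1]{Lo1} E. Looijenga, \emph{Cohomology of $\M_3$ and $\M_3^1$}, Contemp. Math. 150 (1993).

\bibitem[Lo2]{Lo2} E. Looijenga, \emph{On the tautological ring of $\M_g$}, Invent. Math. 121 (1995).

\bibitem[MW]{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[Mi]{Mi} E. Miller, \emph{The homology of the mapping class group}, J. Differential Geom. 24 (1986).

\bibitem[PP]{PP} R. Pandharipande and A. Pixton, \emph{Relations in the tautological ring}, arXiv:1101.2236.

\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, \emph{Relations on $\Mb_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem[PW]{PW} S. Payne and T. Willwacher, \emph{Weight 11 compactly supported cohomology of moduli spaces of curves}, Int. Math. Res. Not. (2024).

\bibitem[Pi]{Pi2} A. Pixton, \emph{The tautological ring of $M_{25}$ is not Gorenstein}, arXiv:2609.15949.

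\bibitem[RW]{RW} O. Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. 18 (2016).

\bibitem[To]{To} O. Tommasi, \emph{Rational cohomology of the moduli space of genus 4 curves}, Compos. Math. 141 (2005).

\bibitem[Yi]{Yi} Q. Yin, \emph{Cycles on curves and Jacobians: a tale of two tautological rings}, Algebr. Geom. 3 (2016).

\end{thebibliography}
\end{document}
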